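\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\act}{\mathfrak{a}}
\newcommand{\Lt}{\widetilde{L}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Prop}{Prop}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Coh}{Coh}

\title[Duality between compact and wrapped Fukaya categories]{Duality between the compact and wrapped Fukaya categories of a Weinstein manifold}
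\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Weinstein manifold of dimension at least four. We prove that every proper module over the wrapped Fukaya category of $X$ is a direct summand of the Floer module of a closed exact immersed Lagrangian with an augmentation. Hence the split-closed compact Fukaya category, with immersed objects, is the category of proper modules over the wrapped category. This was previously known for special classes of manifolds, such as plumbings.

We also recover the wrapped category from closed Lagrangians, without the connectivity and finiteness hypotheses of Ekholm--Lekili. It acts split-faithfully on the Floer complex of one closed immersed Lagrangian in $X$, with coefficients in the Chekanov--Eliashberg algebra of its Legendrian lift. After finitely many handle attachments, it is the endomorphism algebra of a module over the Floer algebra of finitely many embedded spheres.

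As applications, the compact Fukaya category is computed by microlocal sheaves on the skeleton, and homological mirror symmetry for the wrapped category implies homological mirror symmetry for the compact one when the mirror is proper.
\end{abstract}

\maketitle

\section{Introduction}

We start from a model case in topology. Our results are stated in Sections \ref{ssec:first} and \ref{ssec:second}. Section \ref{ssec:earlier} discusses earlier work and the method, and Section \ref{ssec:example} gives two examples.

Let $Q$ be a closed connected manifold. A module over $C_{-*}(\Omega Q)$ is a local system of chain complexes on $Q$, and the algebra itself is the universal local system. In symplectic terms, the wrapped Fukaya category of $T^*Q$ and all of its modules can be seen on one closed Lagrangian, the zero section.

Ekholm and Lekili \cite{EL} studied the corresponding question for a Weinstein manifold $X$ obtained from a subcritical one by attaching handles along a Legendrian link $\Lambda$. The Chekanov--Eliashberg algebra $CE^*(\Lambda)$ computes the wrapped category $\W(X)$, and a filling of $\Lambda$ closes up to a Lagrangian $L\subset X$. They showed that $CE^*(\Lambda)$ determines the Floer algebra $CF^*(L)$, and that the converse holds under simple connectivity and local finiteness hypotheses. Without these hypotheses the converse can fail. Moreover, $\Lambda$ need not have a filling, and in general the skeleton of $X$ is singular.

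This leaves the question of how much of $\W(X)$ is visible to closed Lagrangians. We show that closed immersed Lagrangians always see all of it, up to direct summands. The Reeb chords of their Legendrian lifts play the part of the based loops in $Q$.

Throughout, $\K$ is a field and $X$ is a Weinstein manifold of finite type and dimension $2n\geq 4$, with a trivialization of $2c_1(X)$. Lagrangians are exact, graded and spin. We write $D$ for the union of the cocores of $X$, and $A$ for a DG-algebra quasi-isomorphic to $CW^*(D,D)$. Modules over $\W(X)$ are the same as modules over $A$, and $A\simeq CE^*(\Lambda)$ by \cite{BEE} and \cite[Theorem 2]{EL}.

\subsection{Proper modules come from closed Lagrangians}\label{ssec:first}

A module $M$ over $\W(X)$ is \emph{proper} if $M(T)$ has finite-dimensional total cohomology for every object $T$. The proper modules form a category $\Prop\W(X)$. Augmentations and finite-dimensional representations of $CE^*(\Lambda)$ are examples.

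A generic closed exact immersed Lagrangian $L\subset X$ lifts to an embedded Legendrian $\Lt\subset X\times\R$. An augmentation $\epsilon\colon CE^*(\Lt)\to\K$ is a bounding cochain for $L$. It defines a proper module
\[
\Y(L,\epsilon)=CF^*(-,(L,\epsilon)).
\]

\begin{thm}\label{t:proper}
For every proper module $M$ over $\W(X)$ there are a closed exact immersed Lagrangian $L\subset X$ and an augmentation $\epsilon$ such that
\[
\Y(L,\epsilon)\simeq M\oplus M[1].
\]
Each component of $L$ is a sphere with a single double point.
\end{thm}

Let $\F(X)$ be the Fukaya category of closed pairs $(L,\epsilon)$, and let $\Perf\F(X)$ be its split-closed triangulated envelope. Jeong, Karabas and Lee \cite{JKL1} proved that every such pair is generated by the cocores. Thus $\Y$ is fully faithful, and Theorem \ref{t:proper} identifies its image.

\begin{cor}\label{c:equiv}
For every $X$ as above, $\Y$ induces an equivalence
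\[
\Perf\F(X)\simeq\Prop\W(X).
\]
\end{cor}

The generation theorem of \cite{JKL1} is needed only for Corollary \ref{c:equiv} and its consequences.

\subsection{Recovering the wrapped category}\label{ssec:second}

A single Lagrangian suffices for all modules, proper or not. Write $\mathbf{CF}^*(D,L)$ for the Floer complex with coefficients in $CE^*(\Lt)$. It is free over $CE^*(\Lt)$ on the finite set $D\cap L$, and $A$ acts on it.

\begin{thm}\label{t:universal}
There are a closed exact immersed Lagrangian $L\subset X$ and a DG-algebra map $\rho\colon CE^*(\Lt)\to A$ such that
\[
A\otimes_{CE^*(\Lt)}\mathbf{CF}^*(D,L)\simeq A\oplus A[1]
\]
as $A$-bimodules. In particular:
\begin{enumerate}
\item the action map
\[
A\longrightarrow\RHom_{CE^*(\Lt)}\bigl(\mathbf{CF}^*(D,L),\mathbf{CF}^*(D,L)\bigr)
\]
is split injective as a map of $A$-bimodules;
\item $V\otimes_{CE^*(\Lt)}\mathbf{CF}^*(D,L)\simeq V\oplus V[1]$ for every right $A$-module $V$.
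\end{enumerate}
\end{thm}

The map in (1) is the analogue of the duality map of \cite{EL}. Its coefficient ring is an uncompleted cobar construction on Floer generators of $L$.

If we enlarge $X$, then embedded Lagrangians suffice, and the duality map becomes a quasi-isomorphism.

\begin{thm}\label{t:spheres}
There are a Weinstein manifold $X'$, obtained from $X$ by attaching finitely many critical handles, and embedded Lagrangian spheres $S_1,\dots,S_r\subset X'$, with the following properties. Put
\[
B=\bigoplus_{i,j}CF^*(S_i,S_j),\qquad U=\bigoplus_i CW^*(S_i\cap X,D),
\]
where $B$ acts on $U$ through the restriction functor $q\colon\W(X')\to\W(X)$.
\begin{enumerate}
\item Pullback $\Mod\W(X)\to\Mod B$ is fully faithful. In particular,
\[
A\simeq\RHom_B(U,U).
\]
\item The functor $q^*$ embeds $\Prop\W(X)$ in the category split-generated by $S_1,\dots,S_r$.
\end{enumerate}
\end{thm}

In all three theorems the Lagrangians are constructed for the purpose. We do not give a criterion for Koszul duality to hold for a prescribed filling.

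\subsection{Earlier work and the method}\label{ssec:earlier}

The expectation that compact objects should be described by finite-dimensional modules over an algebra attached to the skeleton goes back to Kontsevich \cite{Ko}. Nadler \cite{Na} proved the analogue of Corollary \ref{c:equiv} for microlocal sheaves. The difficulty in Floer theory is to produce a closed Lagrangian from a module.

This has been done when suitable Lagrangians are known in advance. Examples are cotangent bundles, surfaces \cite{HKK}, and cases of Koszul duality in which the cores generate; see \cite{EL,Li,LU,GG}. The closest result is that of Jeong, Karabas and Lee \cite{JKL2}, who treat plumbings by analysing the proper modules over Ginzburg algebras. For Legendrian knots in $J^1\R$, Pan and Rutherford \cite{PR} showed that augmentations over $\Z/2$ are induced by immersed fillings.

Our argument needs no knowledge of $A$ or of its modules. It has three steps.
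\begin{enumerate}
\item We write $M$ as a summand of a twisted complex of Lagrangian disks, and attach handles along their boundaries. The disks become spheres in a larger manifold $X'$, and the twisted complex becomes a compact object $Z$.
\item The Calabi--Yau property of $\W(X')$ shows that $q^*M$ is a summand of $Z$. If $s$ is the projector onto it, then $\cone(1-s)\simeq q^*M\oplus q^*M[1]$.
\item This cone is supported on two copies of each sphere. Since $q^*M$ vanishes on the new cocores, $1-s$ has coefficient $1$ at the center of each new handle. Surgery at these points therefore leaves the module unchanged, and it removes the Lagrangian from the new cocores. The result lies in $X$.
\end{enumerate}

The individual tools are known. Closing disks to spheres is familiar from Picard--Lefschetz theory \cite{Se}. Duality for proper modules over a smooth Calabi--Yau category appears in \cite{Ke,BD}, and was applied to wrapped categories in \cite{Ga3}. The cone of $1-s$ is the standard device for dealing with summands; compare \cite{Th}. Surgery on augmented Lagrangians was used in \cite{CDGG} to prove generation by cocores. The two-copy construction is reminiscent of Guillermou's doubling of sheaves \cite{Gu}. The new point is that step (2) produces exactly the bounding cochain that step (3) requires.

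\subsection{Two examples}\label{ssec:example}

For $n\geq5$, Lazarev and Sylvan \cite{LS} construct a Weinstein subdomain $X\subset T^*S^n$ whose integral wrapped category is that of $T^*S^n$ with $2$ inverted. It contains no closed embedded exact Lagrangian. Over $\mathbb{Q}$, the zero section of $T^*S^n$ nevertheless defines a nonzero proper module over $\W(X)$, and Theorem \ref{t:proper} realizes it on a closed immersed Lagrangian in $X$. So immersed Lagrangians are necessary in Theorem \ref{t:proper}, and handles are necessary in Theorem \ref{t:spheres}.

For the mirror of the knot $7_2$, it is shown in \cite[Section 6.1]{EL} that the map from $H^0CE^*(\Lambda)$ to the Koszul dual of a torus filling is not injective. By Theorem \ref{t:universal}, the associated Weinstein $4$-manifold contains another closed Lagrangian, which detects every class in $H^*CE^*(\Lambda)$.

\section{Algebraic preliminary}

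Modules, tensor products and colimits are understood in the derived sense. We replace $A_\infty$-categories by DG-categories when convenient, and allow functors to take values in twisted complexes. For a functor $F$, we write $F^*$ for pullback of modules and $F_!$ for its left adjoint.

\subsection{Modules with coefficients}

Fix a DG-algebra $R$. For a DG-category $\cA$, let $\Mod_R\cA$ be the category of right $\cA$-modules with values in left $R$-modules. It is compactly generated by the modules $R\otimes\Y(T)$, where $\Y(T)=\hom(-,T)$. Twisted complexes over $R\otimes\cA$ embed in it fully faithfully.

We call $P\in\Mod_R\cA$ \emph{proper} if every $P(T)$ is a perfect $R$-module, and we then put $P(T)^\vee=\RHom_R(P(T),R)$. Theorem \ref{t:proper} uses only $R=\K$.

Recall that $\cA$ is \emph{smooth} if the diagonal bimodule is perfect. It is \emph{weakly $n$-Calabi--Yau} if, in addition, the dual bimodule $\cA^!$ is isomorphic to $\cA[-n]$.

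\begin{lem}\label{l:duality}
Let $\cA$ be weakly $n$-Calabi--Yau and let $P\in\Mod_R\cA$ be proper. Then $P$ is compact, and
\[
\RHom(P,R\otimes\Y(T))\simeq P(T)^\vee[-n]
\]
for every object $T$.
\end{lem}

\begin{proof}
Let $Q\in\Mod_R\cA$. Since $P$ is proper, the $\cA$-bimodule $\RHom_R(P,Q)$ is $P^\vee\otimes_RQ$. By smoothness,
\begin{align*}
\RHom(P,Q)&\simeq\RHom_{\cA^e}(\cA,P^\vee\otimes_RQ)\\
&\simeq\cA^!\otimes_{\cA^e}(P^\vee\otimes_RQ)
\simeq\cA\otimes_{\cA^e}(P^\vee\otimes_RQ)[-n].
\end{align*}
The last expression commutes with direct sums in $Q$, so $P$ is compact. For $Q=R\otimes\Y(T)$ it equals $\Y(T)\otimes_{\cA}P^\vee[-n]\simeq P(T)^\vee[-n]$.
\end{proof}

\subsection{Lifting summands from a quotient}

\begin{prop}\label{p:split}
Let $\cA$ be weakly $n$-Calabi--Yau, and let $q\colon\cA\to\overline{\cA}$ be the quotient by objects $C_1,\dots,C_r$. Let $M\in\Mod_R\overline{\cA}$ be proper and let $Z\in\Mod_R\cA$. If $M$ is a direct summand of $q_!Z$, then $q^*M$ is a direct summand of $Z$.
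\end{prop}

\begin{proof}
Put $P=q^*M$. The functor $q^*$ is fully faithful, so $q_!P\simeq M$. By adjunction, $q_!$ gives isomorphisms
\[
\RHom(Z,P)\simeq\RHom(q_!Z,M),\qquad\RHom(P,P)\simeq\RHom(M,M).
\]
The module $P$ is proper and $P(C_i)\simeq0$. Hence $\RHom(P,R\otimes\Y(C_i))\simeq0$ by Lemma \ref{l:duality}. Since $P$ is compact, $\RHom(P,-)$ vanishes on the whole localizing subcategory generated by the $R\otimes\Y(C_i)$. This subcategory contains the cone of $Z\to q^*q_!Z$. Thus $q_!$ also gives an isomorphism
\[
\RHom(P,Z)\simeq\RHom(M,q_!Z).
\]
A pair of maps $M\to q_!Z\to M$ whose composite is the identity therefore lifts to a pair $P\to Z\to P$ whose composite is the identity.
\end{proof}

\subsection{Base change}

The next lemma lets us compute $q_!$ by counting polygons.

\begin{lem}\label{l:basechange}
Let $\cA$ be the homotopy pushout of $\cC\xleftarrow{\,i\,}\cI\xrightarrow{\,g\,}\cJ$, where $i$ is fully faithful. Let $j\colon\cC\to\cA$ and $k\colon\cJ\to\cA$ be the structure functors, and let $\pi\colon\cC\to\cC/\cI$ be the quotient. Then the quotient of $\cA$ by the objects of $\cJ$ is a functor $q\colon\cA\to\cC/\cI$ with $qj\simeq\pi$, and
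\[
q_!\simeq\pi_!\,j^*\quad\text{on }\Mod_R\cA.
\]
\end{lem}

\begin{proof}
The first assertion holds because quotients are pushouts along functors to the zero category.

A module $Q$ over $\cA$ consists of modules $Q_{\cC}$ and $Q_{\cJ}$ together with an isomorphism $i^*Q_{\cC}\simeq g^*Q_{\cJ}$. Let $N$ be a $\cJ$-module. Since $i^*i_!\simeq\mathrm{id}$, the pair $(i_!g^*N,N)$ is an $\cA$-module. The complex of maps from it to $Q$ is
\[
\RHom(g^*N,i^*Q_{\cC})\times_{\RHom(g^*N,\,i^*Q_{\cC})}\RHom(N,Q_{\cJ})\simeq\RHom(N,Q_{\cJ}).
\]
So this pair is $k_!N$, and $\pi_!j^*k_!N\simeq\pi_!i_!g^*N\simeq0$.

It follows that $\pi_!j^*$ vanishes on the localizing subcategory generated by the objects of $\cJ$. In particular it inverts $Q\to q^*q_!Q$. Hence
\[
\pi_!j^*Q\simeq\pi_!j^*q^*q_!Q\simeq\pi_!\pi^*q_!Q\simeq q_!Q.\qedhere
\]
\end{proof}

\section{Lagrangian and Legendrian invariants}

This section fixes conventions and states the Floer-theoretic results that we use. Non-compact Lagrangians are embedded and cylindrical at infinity.

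\subsection{Wrapped Fukaya categories}

We use the model of \cite{GPS1,GPS2} and the following facts.

\begin{enumerate}
\item[(W1)] \cite[Section 3]{GPS1}. The category $\W(X)$ is the localization, at continuation morphisms, of a directed category $\cO$ of Lagrangians whose morphisms are unwrapped Floer complexes. One has $HW^*(T,K)=\varinjlim_wHF^*(T^w,K)$, where $T^w$ runs through a cofinal sequence of wrappings. More generally, the $\W(X)$-module induced by an $\cO$-module $N$ has cohomology $\varinjlim_wH^*N(T^w)$ at $T$. This follows from the representable case, because both sides commute with colimits.

\item[(W2)] \cite{CDGG,GPS2}. The cocores generate $\W(X)$.

\item[(W3)] \cite{Ga1,Ga2,CDGG,GPS2}. The category $\W(X)$ is smooth and weakly $n$-Calabi--Yau.

\item[(W4)] \cite{GPS2}. Let $\Gamma\subset\partial_\infty X$ be a link of Legendrian spheres. The stop removal functor $\pi\colon\W(X,\Gamma)\to\W(X)$ is the quotient by the linking disks of $\Gamma$. If $X'$ is obtained by attaching handles along $\Gamma$, then $\W(X')$ is Morita equivalent to the homotopy pushout of
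\[
\W(X,\Gamma)\longleftarrow\textstyle\coprod\W(T^*S^{n-1})\longrightarrow\coprod\W(T^*B^n).
\]
Here the cotangent fibers map to the linking disks on the left and to the new cocores on the right. The functor $j\colon\W(X,\Gamma)\to\W(X')$ regards a Lagrangian that avoids $\Gamma$ at infinity as a Lagrangian in $X'$.
\end{enumerate}

In (W4), let $\cI\subset\W(X,\Gamma)$ be the full subcategory on the linking disks, and let $\cJ$ be the same pushout with $\cI$ in place of $\W(X,\Gamma)$. Then $\W(X')$ is the pushout of $\W(X,\Gamma)\leftarrow\cI\to\cJ$, so Lemma \ref{l:basechange} applies. The resulting functor $q\colon\W(X')\to\W(X)$ is the restriction functor. It is the quotient by the new cocores, and
\begin{equation}\label{eq:bc}
q_!\simeq\pi_!\,j^*.
\end{equation}

\subsection{Immersed Lagrangians}\label{ssec:immersed}

Let $L$ be an exact immersed Lagrangian whose singularities are transverse double points. Choose a potential, that is, a primitive of the Liouville form on each component. This determines the Legendrian lift $\Lt$.

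Each double point gives two Floer generators, one for each ordering of the branches. The \emph{action} $\act(x)$ of a generator is the difference of the potentials of the two branches. We fix its sign so that a holomorphic polygon with inputs $x_1,\dots,x_d$ and output $y$ has area
\begin{equation}\label{eq:area}
\act(y)-\sum_k\act(x_k)>0.
\end{equation}
We assume that no action is zero. The generators of positive action correspond to the Reeb chords of $\Lt$, and we call them \emph{chords}.

The algebra $CE^*(\Lt)$ is free over $\K$ on the chords, a chord of Floer degree $m$ having degree $1-m$. The differential of $y$ counts rigid polygons with output $y$ whose inputs are chords \cite{EES}. For a cylindrical almost complex structure, this agrees with the count of disks in the symplectization \cite{DR2}.

An \emph{$R$-augmentation} is a DG-algebra map $\rho\colon CE^*(\Lt)\to R$. If $L$ is closed, it defines a proper module
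\[
\Y(L,\rho)\in\Mod_R\W(X).
\]
The value of this module at $T$ is the free $R$-module on $T\cap L$. Its operations count polygons with one side on $L$ and any number of additional inputs at chords along that side, weighted by the ordered product of their values under $\rho$. See \cite{AJ,CDGG,Gao,JKL1}; the moduli spaces do not depend on $R$. We read the corners in the order that gives left $R$-modules. The complex $\mathbf{CF}^*(-,L)$ is the case $\rho=\mathrm{id}$, so that
\begin{equation}\label{eq:universal}
\Y(L,\rho)=R\otimes_{CE^*(\Lt)}\mathbf{CF}^*(-,L).
\end{equation}

We call a union $L=L_1\cup\dots\cup L_m$ \emph{ordered} if every generator of $CF^*(L_i,L_j)$ with $i<j$ has positive action. This can always be achieved by adding constants to the potentials. In an ordered union the generators with $i>j$ are not chords. Comparing the polygon counts then gives the following two facts for closed $L$; compare \cite[Section 8]{CDGG}.

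\begin{enumerate}
\item[(O1)] If the $L_i$ are embedded, then $CE^*(\Lt)$ is the cobar construction on the dual of the directed Fukaya category of $L_1,\dots,L_m$. An $R$-augmentation is a twisted complex over $R$ that uses each $L_i$ once, with differential in $\bigoplus_{i<j}R\otimes CF^*(L_i,L_j)$. The module $\Y(L,\rho)$ is the Yoneda module of this twisted complex.

\item[(O2)] If $L=L_1\cup L_2$ is ordered, with the $L_i$ possibly immersed and disconnected, then $\rho$ restricts to $R$-augmentations $\rho_1$ and $\rho_2$. There is an exact triangle
\[
\Y(L_2,\rho_2)\to\Y(L,\rho)\to\Y(L_1,\rho_1)\to\Y(L_2,\rho_2)[1].
\]
\end{enumerate}

\subsection{Surgery}

Let $a_1,\dots,a_r$ be chords of Floer degree one. We call them \emph{short} if two conditions hold.
\begin{itemize}
\item By adding constants to the potentials, their actions can be made arbitrarily small while the actions of all other chords stay above a fixed positive number.
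\item Near each $a_i$ we are given a chart $T^*\R^n$ in which both branches are graphs of differentials, and the height of the upper sheet of the front over the lower one has a non-degenerate minimum at $0$.
\end{itemize}
By the Morse lemma, a change of coordinates preserving the cotangent fibers puts the two sheets in standard form.

Lagrangian surgery at $a_i$ pinches the two sheets together and opens a hole. The new front has a cusp edge along a small sphere around $0\in\R^n$ and is empty inside it. We denote the result of these surgeries by $L^\#$. It is exact, its chords are those of $L$ other than the $a_i$, and in each chart
\begin{equation}\label{eq:hole}
L^\#\cap T^*_0\R^n=\varnothing.
\end{equation}

\begin{thm}[{\cite[Theorem 1.1 and its proof]{DR1}, \cite[Section 8]{CDGG}}]\label{t:DR}
If the surgeries are sufficiently small, the surgery cobordism induces a DG-algebra map $\Phi\colon CE^*(\Lt)\to CE^*(\Lt^\#)$ such that
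\[
\Phi(a_i)=1,\qquad\Phi(c)=\pm c+(\text{a polynomial in chords shorter than }c)
\]
for every other chord $c$. In particular, $\Phi$ induces an isomorphism
\[
CE^*(\Lt)/(a_1-1,\dots,a_r-1)\cong CE^*(\Lt^\#).
\]
\end{thm}

The paper \cite{DR1} treats closed Legendrians over $\Z/2$, and \cite{CDGG} allows cylindrical ends. Orientations for cobordism maps are constructed in \cite{Ka}. The leading terms come from single transversely cut out disks, and we fix the sign of the generator $a_i$ by requiring $\Phi(a_i)=1$.

In \cite{CDGG} it is shown that surgery preserves Floer cohomology groups. We need the same statement for modules.

\begin{prop}\label{p:surgery}
Let $L$ be an ordered union of closed embedded Lagrangians, with short chords $a_1,\dots,a_r$. Let $\rho$ be an $R$-augmentation with $\rho(a_i)=1$ for all $i$. For sufficiently small surgeries, $L^\#$ has an $R$-augmentation $\rho^\#$ with
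\[
\Y(L^\#,\rho^\#)\simeq\Y(L,\rho).
\]
\end{prop}

\begin{proof}
Let $E$ be the twisted complex given by (O1). Let $N$ be a generic Hamiltonian push-off of $L$. It carries a twisted complex $E_N$ with a quasi-isomorphism $u\colon E_N\to E$. Perturb the union $D$ of the cocores so that it is transverse to $N\cup L$ and avoids the double points. Add constants to the potentials so that $D\cup N\cup L$ is ordered. The $a_i$ remain short.

By (O1), $\cone(u)$ is an $R$-augmentation $\sigma$ of $N\cup L$ which extends $\rho$ and whose module is acyclic. Apply Theorem \ref{t:DR} to $D\cup N\cup L$. The map $\Phi$ takes each chord to a sum of composable words with the same endpoints. Since the union is ordered, $\Phi$ therefore restricts to the algebras of $N$, of $L$ and of $N\cup L$. As $\sigma(a_i)=1$, we have $\sigma=\sigma^\#\circ\Phi$ for a unique $R$-augmentation $\sigma^\#$ of $N\cup L^\#$. Let $\rho^\#$ be its restriction to $L^\#$.

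The chords between $D$ and $N\cup L$ generate a finite semi-free DG-module over the algebra of $N\cup L$. Its dual with values in $R$ is $\Y(N\cup L,\sigma)(D)$. The same holds after surgery, and $\Phi$ is triangular on these generators with diagonal entries $\pm1$. Hence
\[
\Y(N\cup L^\#,\sigma^\#)(D)\cong\Y(N\cup L,\sigma)(D)\simeq0.
\]
By (W2), the whole module $\Y(N\cup L^\#,\sigma^\#)$ is acyclic.

Over $N$ the cobordism is a trivial cylinder. So $\Phi$ restricts there to the identity, or to a map homotopic to it if the almost complex structure is perturbed. Thus $\sigma^\#|_N$ still represents $E_N[1]$. The triangle (O2) now gives $\Y(L^\#,\rho^\#)\simeq E_N\simeq E$.
\end{proof}

\section{From modules to Lagrangian spheres}\label{sec:spheres}

Fix a DG-algebra $R$ and a proper module $M\in\Mod_R\W(X)$.

\subsection{A twisted complex of disks}

\begin{lem}\label{l:disks}
There are pairwise transverse Lagrangian disks $K_1,\dots,K_r\subset X$, with disjoint boundaries at infinity, and a twisted complex $Z_X$ on them such that $M$ is a direct summand of $Z_X$. The complex uses each $K_i$ once, and its differential lies in $\bigoplus_{i<j}R\otimes CF^*(K_i,K_j)$.
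\end{lem}

\begin{proof}
By (W3) and Lemma \ref{l:duality}, $M$ is compact. By (W2), it is a summand of a module obtained from $0$ by finitely many steps
\[
E\rightsquigarrow\cone\bigl(R\otimes\Y(T)\to E\bigr),
\]
where $T$ is a cocore with some grading.

Suppose that $E$ is already a twisted complex of the required form. By (W1), the morphism lies in
\[
H^0E(T)=\varinjlim_wH^0\,CF^*(T^w,E).
\]
So it is represented by a cocycle in the unwrapped complex $CF^*(T^w,E)$ for some wrapping $T^w$. We may take $T^w$ in general position with respect to the earlier disks. We add it as the first disk in the order and take the cone.
\end{proof}

\subsection{Attaching handles}

Let $\Gamma=\bigcup_i\partial_\infty K_i$. Choose a Weinstein domain $X_0\subset X$ outside which the $K_i$ are cylindrical. Attach handles to $X_0$ along $\Gamma$, and let $X'$ be the completion. Let $C_i$ be the new cocores and $o_i\in C_i$ their centers.

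Every point outside the $C_i$ flows backwards into $X_0$. We may therefore identify
\begin{equation}\label{eq:open}
X=X'\setminus(C_1\cup\dots\cup C_r)
\end{equation}
compatibly with the Liouville forms. The disk $K_i$ closes up to an embedded Lagrangian sphere $S_i=K_i\cup\{o_i\}$. This sphere meets $C_i$ transversely at $o_i$ and is disjoint from the other new cocores. Since each component of $\Gamma$ bounds a graded disk, the grading structure extends to $X'$ so that the $S_i$ are graded.

We use the integrated maximum principle \cite[Lemma 7.2]{AS} in the following form. Suppose that the almost complex structure has contact type along $\partial X_0$ and that the boundary conditions are tangent to the Liouville field outside $X_0$. Then every holomorphic polygon with all corners in $X_0$ is contained in $X_0$.

In particular, the directed Fukaya categories of $(K_i)$ and $(S_i)$ coincide. Hence $Z_X$ defines a twisted complex $Z$ on $S_1,\dots,S_r$.

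\begin{lem}\label{l:restrict}
We have $q_!Z\simeq Z_X$. If $(L,\rho)$ is a closed augmented Lagrangian in $X'$ that is disjoint from the $C_i$, then $q_!\Y_{X'}(L,\rho)\simeq\Y_X(L,\rho)$.
\end{lem}

\begin{proof}
By \eqref{eq:open} we may enlarge $X_0$ so that it contains $L$. Let $\cO$ be a directed category of Lagrangians that are cylindrical outside $X_0$ and avoid $\Gamma$ at infinity. The Liouville flow and a small perturbation bring any Lagrangian to this form. We can therefore choose $\cO$ so that both $\W(X,\Gamma)$ and $\W(X)$ are localizations of it.

The Lagrangians $S_i$ and $L$ are closed, so their modules over $\W(X')$ are computed by unwrapped Floer complexes. The pullbacks of these modules to $\cO$ count polygons in $X'$ whose corners lie in $X_0$. By the maximum principle, these are polygons in $X_0$. So the pullbacks are the $\cO$-modules $CF^*_X(-,Z_X)$ and $CF^*_X(-,(L,\rho))$.

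By (W1), the $\W(X)$-modules that they induce are $Z_X$ and $\Y_X(L,\rho)$. On the other hand, pulling back to $\cO$ and inducing to $\W(X)$ is the functor $\pi_!j^*$, which is $q_!$ by \eqref{eq:bc}.
\end{proof}

\begin{prop}\label{p:projector}
The module $P=q^*M$ is a direct summand of $Z$. The corresponding projector $s\in H^0\hom(Z,Z)$ acts as zero on $H^*Z(C_i)$ for all $i$, and
\[
\cone(1-s)\simeq P\oplus P[1].
\]
\end{prop}

\begin{proof}
The manifold $X'$ is Weinstein, so $\W(X')$ is weakly Calabi--Yau by (W3). By Lemmas \ref{l:disks} and \ref{l:restrict}, $M$ is a summand of $q_!Z$. Proposition \ref{p:split} gives $Z\simeq P\oplus P'$. The projector $s$ factors through $P$, and $P(C_i)\simeq0$. Finally, $1-s$ is zero on $P$ and the identity on $P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spheres}]
Take $R=A$ and $M=CW^*(-,D)$, the diagonal bimodule. It is proper over $A$ by (W2). Construct $X'$, the spheres $S_i$ and the complex $Z$ as above.

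Every $\W(X)$-module has the form $V\otimes_AM$ for a right $A$-module $V$. By Proposition \ref{p:projector}, its pullback $V\otimes_AP$ is a summand of $V\otimes_AZ$. The latter is a finite iterated extension of the modules $V\otimes_{\K}\Y(S_i)$. If $V$ has finite-dimensional cohomology, this shows that the pullback is split-generated by the $S_i$, which proves (2).

For arbitrary $V$, the pullback lies in the localizing subcategory generated by the $S_i$. Restriction to the full subcategory on the $S_i$ is fully faithful on this localizing subcategory. Since $q^*$ is also fully faithful, so is $\Mod\W(X)\to\Mod B$. By the argument of Lemma \ref{l:restrict}, $q(S_i)\simeq K_i$, so this functor takes $\Y(D)$ to $U$. This proves (1).
\end{proof}

\section{From Lagrangian spheres to closed Lagrangians in $X$}

We now prove the following statement, which contains Theorems \ref{t:proper} and \ref{t:universal}.

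\begin{thm}\label{t:main}
Let $R$ be a DG-algebra and let $M\in\Mod_R\W(X)$ be proper. There are a closed exact immersed Lagrangian $L\subset X$ and an $R$-augmentation $\rho$ with $\Y(L,\rho)\simeq M\oplus M[1]$. Each component of $L$ is a sphere with a single double point.
\end{thm}

We keep the notation of Section \ref{sec:spheres}. The plan is to represent $\cone(1-s)$ by an augmentation to which Proposition \ref{p:surgery} applies.

\subsection{Parallel copies}

The projector $s$ may have components from $S_i$ to $S_j$ for all $i$ and $j$. We therefore need copies $S_j'$ such that every generator of every $CF^*(S_i,S_j')$ is a chord. At the same time we need a short chord at each $o_i$. We achieve both by separating the two copies in action inside the handles.

Choose a Weinstein neighborhood of $S_i$ that meets $C_i$ exactly in the fiber over $o_i$ and avoids the other new cocores. Choose a function $h_i\colon S_i\to[0,\eta]$ with the following properties. It has a non-degenerate minimum of value $0$ at $o_i$, increases radially on a small disk around $o_i$, and equals $\eta$ outside that disk. Here $\eta>0$ is the same for all $i$, and is small enough that the graphs of $\pm dh_i$ lie in the neighborhoods.

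Choose potentials for which $S_1\cup\dots\cup S_r$ is ordered. The Liouville flow for time $-t$ multiplies all actions by $e^{-t}$ and does not change the $S_i$ as subsets outside $X_0$. It moves each $S_i$ by a Hamiltonian isotopy and carries $Z$ to a quasi-isomorphic twisted complex. We may thus assume, with $\eta$ unchanged, that
\begin{equation}\label{eq:small}
|\act(x)|<\eta/2\quad\text{for every generator }x\text{ of }CF^*(S_i,S_j),\ i\neq j.
\end{equation}

Since $S_i$ is a union of two disks, it has a Morse function $g_i$ with exactly two critical points. We take its minimum at $o_i$, with value $0$, and take it radially increasing on the small disk. For small $\delta>0$, let $S_i'$ be the graph of $\pm d(h_i+\delta g_i)$, with the grading transported from $S_i$. We choose the sign and the potential so that the generator of $CF^*(S_i,S_i')$ at a critical point $p$ has action
\[
\ell+h_i(p)+\delta g_i(p),
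\]
where $\ell>0$ is a free parameter. For generic $g_i$ the union
\[
\mathbb{S}=S_1\cup\dots\cup S_r\cup S_1'\cup\dots\cup S_r'
\]
has only transverse double points.

The complex $CF^*(S_i,S_i')$ is the Morse cochain complex of $h_i+\delta g_i$. Its generator $a_i$ at $o_i$ has degree $0$ and action $\ell$, and is a quasi-isomorphism $S_i\to S_i'$. Its other generator has action greater than $\eta$.

For $i\ne j$, each generator of $CF^*(S_i,S_j')$ lies near a generator $x$ of $CF^*(S_i,S_j)$. Its action is $\act(x)+\eta+\ell+O(\delta)$, which exceeds $\eta/4$ by \eqref{eq:small}. The corresponding generator of $CF^*(S_i',S_j')$ has action $\act(x)+O(\delta)$, independently of $\ell$. This is positive for $i<j$.

Thus, for small $\delta$, the union $\mathbb{S}$ is ordered, and the chords other than the $a_i$ have actions bounded below independently of $\ell$. We take $\ell$ so small that
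\begin{equation}\label{eq:gap}
\text{every chord other than }a_1,\dots,a_r\text{ has action greater than }2\ell.
\end{equation}

\subsection{The coefficient at the center of a handle}

There are a twisted complex $Z'$ on $S_1',\dots,S_r'$ and a triangular quasi-isomorphism $c\colon Z\to Z'$ with diagonal entries $1\otimes a_i$. To construct them, argue by descending induction. Suppose that $c$ has been defined on the subcomplexes $Z_{>i}\to Z'_{>i}$. Composition with $a_i$ is a quasi-isomorphism $\hom(S_i',Z'_{>i})\to\hom(S_i,Z'_{>i})$. So the attaching map of $S_i$, followed by $c$, factors through $a_i$ up to homotopy. The factorization is the attaching map of $S_i'$, and the homotopy gives the new off-diagonal entries of $c$.

We compute morphisms from $Z$ to $Z'$ in the complex
\[
\hom(Z,Z')=\bigoplus_{i,j}R\otimes CF^*(S_i,S_j').
\]
For an element $b$ of this complex, let $b_i\in R$ be the coefficient of $a_i$. Thus $c_i=1$.

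\begin{lem}\label{l:coefficient}
The class $c\circ(1-s)$ is represented by a cocycle $f$ with $f_i=1$ for every $i$.
\end{lem}

\begin{proof}
Every input of a polygon contributing to the differential of $\hom(Z,Z')$ is a chord, so it has action at least $\ell$. By \eqref{eq:area}, no such polygon has output $a_i$. Hence $b\mapsto(b_1,\dots,b_r)$ is a surjective chain map $\hom(Z,Z')\to R^r$.

Next we identify $b_i$ with the action of $b$ on the cocore $C_i$. Let $C$ be a small Hamiltonian push-off of $C_i$ that is a cotangent fiber over a point near $o_i$. It meets $\mathbb{S}$ in just two points, $x\in S_i$ and $x'\in S_i'$. If $C$ is close enough to $C_i$, then $\act(x')-\act(x)<2\ell$. We have $Z(C)=R\,x$ and $Z'(C)=R\,x'$.

The map $Z(C)\to Z'(C)$ induced by $b$ counts polygons with input $x$, output $x'$, and further inputs at chords. By \eqref{eq:area} and \eqref{eq:gap}, there is exactly one further input, and it is $a_i$. Up to a Koszul sign, the map is therefore
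\[
x\mapsto\nu\,b_i\,x',\qquad\text{where }\mu^2(a_i,x)=\nu x'.
\]
The scalar $\nu\in\K$ is nonzero because $a_i$ is a quasi-isomorphism.

Now let $b$ be a cocycle representing $c\circ s$. By Proposition \ref{p:projector} it acts as zero on $H^*Z(C)$, so $b_i$ is a coboundary in $R$. By the first paragraph, we can subtract a coboundary from $b$ so that $b_i=0$ for all $i$. Put $f=c-b$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}]
The twisted complex $\cone(f)$ uses each $S_i[1]$ and each $S_i'$ once. Its differential consists of those of $Z$ and $Z'$ together with $f$, so it is supported on chords of $\mathbb{S}$. By (O1) it is an $R$-augmentation $\rho_0$ of $\mathbb{S}$, where the gradings of the $S_i$ are shifted by one. By Proposition \ref{p:projector},
\[
\Y_{X'}(\mathbb{S},\rho_0)\simeq\cone(1-s)\simeq q^*(M\oplus M[1]).
\]

After the shift, the $a_i$ have Floer degree one. They are short, because $\ell$ may be decreased freely and $h_i+\delta g_i$ has a non-degenerate minimum at $o_i$. By Lemma \ref{l:coefficient}, $\rho_0(a_i)=1$. Proposition \ref{p:surgery}, applied in $X'$, gives an $R$-augmentation $\rho$ of $L=\mathbb{S}^\#$ with
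\[
\Y_{X'}(L,\rho)\simeq q^*(M\oplus M[1]).
\]

The Lagrangian $\mathbb{S}$ meets $C_i$ only at $o_i$, and $C_i$ is the central fiber of the surgery chart. By \eqref{eq:hole}, $L$ is disjoint from every $C_i$. So $L\subset X$ by \eqref{eq:open}, and Lemma \ref{l:restrict} gives
\[
\Y_X(L,\rho)\simeq q_!q^*(M\oplus M[1])\simeq M\oplus M[1].
\]

Finally, the $i$th component of $L$ is the double of the complement of a small disk in $S_i$. It is a sphere, and its only double point lies over the maximum of $g_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proper} and Corollary \ref{c:equiv}]
Theorem \ref{t:proper} is the case $R=\K$ of Theorem \ref{t:main}. By \cite{JKL1}, each object of $\F(X)$ is isomorphic, in the wrapped category with immersed objects, to a twisted complex of cocores. Hence $\Y\colon\Perf\F(X)\to\Prop\W(X)$ is fully faithful. Its image is closed under summands, so by Theorem \ref{t:proper} it is essentially surjective.
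\end{proof}

\begin{proof}[Proof of Theorem \ref{t:universal}]
Apply Theorem \ref{t:main} to $R=A$ and the diagonal bimodule. By \eqref{eq:universal} this gives the stated isomorphism of bimodules. Tensoring it with $V$ over $A$ gives (2).

For (1), compose the action map with extension of scalars along $\rho$, and then with projection to the first diagonal entry:
\begin{align*}
A&\to\RHom_{CE^*(\Lt)}\bigl(\mathbf{CF}^*(D,L),\mathbf{CF}^*(D,L)\bigr)\\
&\to\RHom_A(A\oplus A[1],A\oplus A[1])\to\RHom_A(A,A).
\end{align*}
These are maps of $A$-bimodules. The composite is the action of $A$ on itself by right multiplication, which is a quasi-isomorphism.
\end{proof}

\begin{rem}
The triangulated envelope of $\F(X)$, taken without split closure, is dense in $\Prop\W(X)$. By Thomason's classification of dense subcategories \cite{Th}, a proper module lies in this envelope if and only if its class in $K_0(\Prop\W(X))$ is an integral combination of classes of closed augmented Lagrangians. So the only obstruction to removing the summand $M[1]$ lies in the Grothendieck group.
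\end{rem}

\section{Applications}

\subsection{Existence of closed Lagrangians}

Let $X$ be obtained from a subcritical manifold by attaching handles along $\Lambda$. We do not assume that $\Lambda$ has a filling.

\begin{cor}
The manifold $X$ contains a closed exact immersed Lagrangian with an augmentation $\epsilon$ and nonzero self-Floer cohomology if and only if $CE^*(\Lambda)$ has a DG-module whose total cohomology is finite-dimensional and nonzero. In particular, such a Lagrangian exists whenever $\Lambda$ is nonempty and has a graded augmentation.
\end{cor}

\begin{proof}
The first condition says that $\F(X)$ has a nonzero object. The second says that $\Prop\W(X)$ has one. Apply Corollary \ref{c:equiv}.
\end{proof}

\subsection{Microlocal sheaves}

Suppose that $X$ is real analytic and is stably polarized by a spin bundle, and use the induced grading. Let $\mathfrak{c}$ be the skeleton. Ganatra, Pardon and Shende \cite{GPS3} identify the category of microlocal sheaves on $\mathfrak{c}$ with the category of modules over $\W(X)^{op}$. Under this identification, evaluation on a cocore is the corresponding microstalk.

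\begin{cor}
The category $\Perf\F(X)^{op}$ is equivalent to the category of microlocal sheaves on $\mathfrak{c}$ with perfect microstalks.
\end{cor}

\begin{proof}
By (W2), these sheaves correspond to the proper modules over $\W(X)^{op}$. Linear duality identifies that category with $(\Prop\W(X))^{op}$. Apply Corollary \ref{c:equiv}.
\end{proof}

Thus the compact Fukaya category is itself the category of global sections of a sheaf of categories on the skeleton.

\subsection{Mirror symmetry}

\begin{cor}
Suppose that $\Perf\W(X)\simeq D^b\Coh(Y)$ for a separated scheme $Y$ of finite type over $\K$.
\begin{enumerate}
\item Every perfect complex on $Y$ with proper support corresponds to a summand of a closed augmented Lagrangian in $X$. This applies in particular to the structure sheaf of every regular closed point.
\item If $Y$ is proper, the equivalence restricts to $\Perf\F(X)\simeq\Perf(Y)$.
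\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{l:duality} to $\W(X)$ and to its opposite. This identifies $\Prop\W(X)$ with the category of those $E\in\Perf\W(X)$ for which $\RHom(E,G)$ has finite-dimensional total cohomology for all $G\in\Perf\W(X)$.

A perfect complex with proper support has this property, so (1) follows from Theorem \ref{t:proper}. Conversely, suppose that $E\in D^b\Coh(Y)$ has this property. Taking for $G$ the residue fields of closed points shows that $E$ is perfect. Now (2) follows from Corollary \ref{c:equiv}.
\end{proof}

\begin{thebibliography}{CDGG}

\bibitem[AS]{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem[AJ]{AJ} M. Akaho and D. Joyce, \emph{Immersed Lagrangian Floer theory}, J. Differential Geom. 86 (2010).

\bibitem[BEE]{BEE} F. Bourgeois, T. Ekholm and Y. Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).

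\bibitem[BD]{BD} C. Brav and T. Dyckerhoff, \emph{Relative Calabi--Yau structures}, Compos. Math. 155 (2019).

\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:1712.09126.

\bibitem[DR1]{DR1} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).

\bibitem[DR2]{DR2} G. Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\R$ and applications}, Quantum Topol. 7 (2016).

\bibitem[EES]{EES} T. Ekholm, J. Etnyre and M. Sullivan, \emph{Legendrian contact homology in $P\times\R$}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).

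\bibitem[Ga1]{Ga1} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem[Ga2]{Ga2} S. Ganatra, \emph{Cyclic homology, $S^1$-equivariant Floer cohomology and Calabi--Yau structures}, Geom. Topol. 27 (2023).

\bibitem[Ga3]{Ga3} S. Ganatra, \emph{Categorical non-properness in wrapped Floer theory}, arXiv:2104.06516.

\bibitem[GPS1]{GPS1} S. Ganatra, J. Pardon and V. Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).

\bibitem[GPS2]{GPS2} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[GPS3]{GPS3} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Gao]{Gao} Y. Gao, \emph{Functors of wrapped Fukaya categories from Lagrangian correspondences}, arXiv:1712.00225.

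\bibitem[GG]{GG} Y. Gao and Z. Gao, \emph{Koszul duality for boundary categories}, arXiv:2611.02080.

\bibitem[Gu]{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[HKK]{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem[JKL1]{JKL1} W. Jeong, D. Karabas and S. Lee, \emph{Generation of immersed Lagrangians by cocores}, arXiv:2605.09082.

\bibitem[JKL2]{JKL2} W. Jeong, D. Karabas and S. Lee, \emph{Proper modules over Ginzburg dg algebras and compact Fukaya categories of plumbings}, arXiv:2605.08969.

\bibitem[Ka]{Ka} C. Karlsson, \emph{A note on coherent orientations for exact Lagrangian cobordisms}, Quantum Topol. 11 (2020).

\bibitem[Ke]{Ke} B. Keller, \emph{Calabi--Yau triangulated categories}, in: Trends in representation theory of algebras and related topics, EMS, 2008.

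\bibitem[Ko]{Ko} M. Kontsevich, \emph{Symplectic geometry of homological algebra}, lecture notes, 2009.

\bibitem[LS]{LS} O. Lazarev and Z. Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023); arXiv:2009.09490.

\bibitem[LU]{LU} Y. Lekili and K. Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, J. Topol. 15 (2022).

\bibitem[Li]{Li} Y. Li, \emph{Koszul duality via suspending Lefschetz fibrations}, J. Topol. 12 (2019).

\bibitem[Na]{Na} D. Nadler, \emph{Wrapped microlocal sheaves on pairs of pants}, arXiv:1604.00114.

\bibitem[PR]{PR} Y. Pan and D. Rutherford, \emph{Augmentations and immersed Lagrangian fillings}, J. Topol. 16 (2023).

\bibitem[Se]{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem[Th]{Th} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

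\end{thebibliography}

\end{document}
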